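\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Floquet Theorem for Almost Every Pair of Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every real analytic Hermitian matrix function $H$ on $\T^2$, the system $i\dot\psi=H(\theta+t\omega)\psi$ is analytically reducible to constant coefficients for almost every $\omega\in\R^2$. There is no smallness or nondegeneracy assumption, and the size of the matrices is arbitrary. This follows from a zero-one law for analytic families of $U(d)$-cocycles parametrized by the frequency: either almost every member is reducible, or every member with irrational frequency is ballistic. The same alternative holds for all translation invariant one-dimensional quantum walks in an electric field. We obtain the conjugacy by treating the nonabelian cohomological equation as a matrix version of the Maryland model.
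\end{abstract}

\maketitle

\section{Introduction}

A $d$-level quantum system driven by two frequencies is described by the equation
\begin{equation}\label{flow}
i\dot\psi=H(\theta+t\omega)\psi,\qquad \psi(t)\in\C^d,
\end{equation}
where $H$ is a real analytic map from $\T^2=\R^2/\Z^2$ to the Hermitian $d\times d$ matrices. Here $\omega=(\omega_1,\omega_2)$ is the frequency vector and $\theta$ is the initial phase. Let $\Phi(t,\theta)$ be the propagator. The system is {\it reducible} if there are a real analytic $W:\T^2\to U(d)$ and a constant Hermitian matrix $E$ with
\[
\Phi(t,\theta)=W(\theta+t\omega)\,e^{-itE}\,W(\theta)^{-1}.
\]
All solutions are then quasiperiodic.

With one frequency, every system is reducible by Floquet's theorem. With two frequencies there are small denominators, and reducibility can fail. For weak driving, KAM theory shows that failure is rare. What happens for strong driving has been debated since the 1980s. Numerical work of Pomeau, Dorizzi and Grammaticos \cite{PDG} suggested that a strongly driven two-level system becomes chaotic, a conclusion disputed in \cite{BM}. Blekher, Jauslin and Lebowitz \cite{BJL} proved stability results for weak driving and constructed examples with continuous spectrum. The question returned with topological frequency conversion \cite{MRH,CMC}, a steady transfer of energy between the two drives, which cannot last forever in a reducible system.

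We show that, whatever the strength of the driving, reducibility fails only on a null set of frequencies.

\begin{theorem}\label{main}
For every $d\ge1$, every real analytic Hermitian $H$ and every $\omega_1\neq0$, system \eqref{flow} is reducible for Lebesgue almost every $\omega_2\in\R$.
\end{theorem}

\begin{remark}
An exceptional set is unavoidable. Liouville frequencies produce one already for $d=1$. No Diophantine condition suffices for all $H$, because of Eliasson's ergodic examples \cite{El}. Our exceptional set depends on $H$, and we do not describe it arithmetically. We make no claim for three or more frequencies.
\end{remark}

Earlier results on compact groups are of two kinds. The local ones concern systems close to a constant, with a fixed Diophantine frequency. They give reducibility for almost every value of an external parameter, under a nondegeneracy condition: see Krikorian \cite{K99} and He and You \cite{HY}. The global ones begin with Krikorian's theorem \cite{K01} that, for a full measure set of frequencies, reducible cocycles are dense among the smooth $SU(2)$-cocycles over a circle rotation. Fr\k{a}czek \cite{Fr} studied the degree, which is the global obstruction in that theory. Karaliolios \cite{Ka} extended the theory to semisimple compact groups, and Hou, Pan and Zhou \cite{HPZ} classified analytic $SO(3)$-cocycles up to almost conjugacy. These results give density or almost reducibility. To obtain reducibility of a prescribed system from them, one would have to know that its degree vanishes, and then verify nondegeneracy after a non-explicit conjugation. As far as we are aware, Theorem \ref{main} is new even for $d=2$.

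Our second result concerns cocycles, where there are true global obstructions. Let $I$ be an open interval and let $A:I\times\T\to U(d)$ be real analytic. The first variable is the frequency, and we often suppress it. Put
\[
A_t(x)=A(\alpha,x+(t-1)\alpha)\cdots A(\alpha,x),\qquad
v(\alpha)=\lim_{t\to\infty}\frac1t\int_\T\|\partial_xA_t(x)\|\,dx .
\]
By subadditivity the limit exists and is an infimum. It measures the size of the degree of \cite{K01,Fr,Ka}. We call the cocycle {\it ballistic} at $\alpha$ if $v(\alpha)>0$. It is {\it reducible} at $\alpha$ if $B(x+\alpha)^{-1}A(\alpha,x)B(x)$ is constant for some real analytic $B:\T\to U(d)$. A reducible cocycle has $\partial_xA_t$ bounded, so it is not ballistic.

\begin{theorem}\label{law}
For every real analytic $A:I\times\T\to U(d)$, exactly one of the following holds:
\begin{enumerate}
\item the cocycle is reducible for almost every $\alpha\in I$;
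\item the cocycle is ballistic for every irrational $\alpha\in I$.
\end{enumerate}
\end{theorem}

Write $e(x)=e^{2\pi ix}$. The second case occurs for $A=\operatorname{diag}(e(x),e(-x))$. To give a criterion for the first, identify $L^2(\T,\C^d)$ with $\ell^2(\Z,\C^d)$ by $\psi(x)=\sum\psi_ne(nx)$. Let $P_+$ and $P_-$ be the projections onto $n\ge0$ and $n<0$.

\begin{theorem}\label{toeplitz}
Let $A:\T\to U(d)$ be real analytic and independent of $\alpha$. If the Toeplitz operator $P_+AP_+$ is invertible on the range of $P_+$, then the cocycle is reducible for almost every $\alpha$.
\end{theorem}

\begin{remark}
If $\det A$ has winding number $k$, then $|\int\tr(A_t^{-1}\partial_xA_t)\,dx|=2\pi|k|t$, so
\begin{equation}\label{wind}
v(\alpha)\ge2\pi|k|/d .
\end{equation}
Thus $k=0$ is necessary for reducibility. Among loops with $k=0$, the hypothesis of Theorem \ref{toeplitz} holds on an open dense set, the big cell of the Birkhoff decomposition \cite[Ch.~8]{PS}.
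\end{remark}

Let $(X\psi)_n=n\psi_n$, let $T$ be multiplication by $A(x)^{-1}$, and set
\begin{equation}\label{U}
U=Te(\alpha X),\qquad\text{so that}\qquad (U^t\psi)(x)=A_t(x)^{-1}\psi(x+t\alpha).
\end{equation}
If $A$ does not depend on $\alpha$, then $T$ is an arbitrary translation invariant quantum walk with exponentially decaying hopping, and $U$ is this walk in the electric field $\alpha$. Cedzich and Werner \cite{CW} proved localization for almost every field for shift-coin walks with $d=2$. We obtain the general case. Below, $F(m,n)$ denotes a $d\times d$ block of an operator $F$.

\begin{corollary}\label{walk}
For every such walk one of the following holds. Either for almost every $\alpha$ there are $C,c>0$ with $\sup_t\|U^t(m,n)\|\le Ce^{-c|m-n|}$, or for every irrational $\alpha$ there is $c>0$ with $\sum_nn^2\|U^t(n,0)\|^2\ge ct^2$ for all $t\geq 1$.
\end{corollary}

Our approach is related to the analysis of the Maryland model by Jitomirskaya and Liu \cite{JL}, which builds on \cite{GFP,Si}. After Cayley and Fourier transforms, the Maryland eigenvalue equation is the case $d=1$ of
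\begin{equation}\label{coh}
\psi(x+\alpha)=\lambda A(x)\psi(x),\qquad\text{that is,}\qquad U\psi=\lambda\psi .
\end{equation}
In \cite{JL} localization is obtained by showing that distributional solutions of \eqref{coh} are analytic, which rests on solving the scalar cohomological equation. For $d>1$ that equation cannot be solved by Fourier series, so we run the correspondence backwards: we prove localization directly and assemble the conjugacy from eigenfunctions. Two devices of \cite{JL} have analogues in our proof. One is to separate an analytic numerator, which obeys a uniform upper bound, from a scalar singular factor. Their product of cosines corresponds to a characteristic polynomial here. The other is to move a parameter into the complex domain, where the problem simplifies, and to return by Jensen's formula and the quantization of acceleration.

The main new step is the exclusion of ballistic motion. Making the {\it frequency} complex damps waves on the right half-line and amplifies them on the left. A wave that travels to the right without reflection then becomes a null vector. Jensen's inequality shows that such vectors are absent for almost every real frequency once they are absent for one complex frequency. That ballistic waves are reflectionless is in the spirit of Kotani theory and of its dynamical form in \cite{BRS}. The localization argument uses Cramer's rule as in \cite{J99}, and removes double resonances by varying the frequency as in \cite{BG}. The Cayley transform was also used recently, together with Weyl sums, by Shi and Wen \cite{SW} for a lattice model arising from the kicked rotor.

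We exclude ballistic motion in \S2 and prove localization in \S3. In \S4 we find the complex frequency needed in \S2, and in \S5 we deduce the results above. Two technical estimates are left to the appendices.

\section{Absence of ballistic motion}

In this section and the next, $J\subset I$ is a compact interval and $\det A(\alpha,\cdot)$ has winding number zero. Positive constants $C,c$ may change from line to line. We write $1_\Lambda$ for the projection onto $\Lambda\subset\Z$, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $dz$ for normalized arc length on the unit circle. The shift $S$, which is multiplication by $e(x)$, satisfies
\begin{equation}\label{cov}
US=e(\alpha)SU .
\end{equation}
Let $|n|_\Lambda$ be the distance from $n$ to whichever of $\Lambda$, $\Lambda^c$ does not contain it. The following unitary truncations are constructed in Appendix A.

\begin{lemma}\label{trunc}
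There are a rectangle $\Omega=J+i[0,b]$, $b>0$, and invertible operators $T_\Lambda$ on $\ell^2(\Lambda,\C^d)$, $\Lambda\subset\Z$, which are holomorphic in $\alpha$ near $\Omega$ and unitary for real $\alpha$, with $T_\Z=T$. Uniformly in $\Lambda$ and $\alpha\in\Omega$,
\begin{gather}
\|T_\Lambda^{\pm1}(m,n)\|\le Ce^{-c|m-n|},\qquad \|\partial_\alpha T_\Lambda^{\pm1}\|\le C,\label{t1}\\
\|(T-T_\Lambda\oplus T_{\Lambda^c})(m,n)\|\le Ce^{-c(|m-n|+|m|_\Lambda+|n|_\Lambda)}.\label{t2}
\end{gather}
For real $\alpha$, the operator $U_\Lambda=T_\Lambda e(\alpha X)$ satisfies
\begin{equation}\label{t3}
\|U^t(n,n)-U_\Lambda^t(n,n)\|\le C^te^{-c|n|_\Lambda},\qquad n\in\Lambda,\ t\ge1 .
\end{equation}
If $A$ does not depend on $\alpha$, then $b$ can be any positive number.
\end{lemma}

Let $\sigma=P_+-P_-$. For $\alpha\in\Omega$, $|z|=1$ and $0\le\rho\le1$, define the bounded operators
\begin{equation}\label{Q}
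D=e^{-\rho}z^{\sigma}e(\alpha|X|),\qquad Q(\alpha,z,\rho)=P_++P_-D-T(P_+D+P_-).
\end{equation}
For real $\alpha$ we have
\begin{equation}\label{Qreal}
Q=Q^\flat\,(P_++P_-D),\qquad Q^\flat=1-zUe^{-\rho\sigma}.
\end{equation}
The goal of the section is the following statement.

\begin{theorem}\label{noball}
Suppose that $Q(\alpha_*,z_*,0)$ is injective for some interior point $\alpha_*$ of $\Omega$ and some $|z_*|=1$. Then $v(\alpha)=0$ for almost every $\alpha\in J$.
\end{theorem}

For real $\alpha$ and $\varepsilon,\rho>0$, let $\Pi_\varepsilon$ be the spectral projection of $|Q^\flat|$ for the interval $[0,\varepsilon\rho]$, and let $N_\varepsilon(\alpha,z,\rho)$ be its rank. It is a Borel function, since $|Q^\flat|^2$ is strongly continuous in the parameters. We bound it from below at ballistic frequencies and from above on average.

\begin{proposition}\label{lower}
If $\alpha$ is irrational and $v(\alpha)>0$, there is $c(\alpha)>0$ such that for every $\varepsilon>0$,
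\[
\liminf_{\rho\to0}\int N_\varepsilon(\alpha,z,\rho)\,dz\ge c(\alpha).
\]
\end{proposition}

\begin{proof}
By \eqref{U}, $V_t=U^{-t}XU^t-X$ is multiplication by a Hermitian matrix function. For $t\ge1$,
\begin{equation}\label{Vt}
V_t(x+t\alpha)=-\frac1{2\pi i}\,\partial_xA_t(x)\,A_t(x)^{-1}.
\end{equation}
Moreover $V_t=\sum_{s=0}^{t-1}U^{-s}V_1U^s$ and $V_{-t}=-\sum_{s=1}^{t}U^{s}V_1U^{-s}$. Conjugation by $U$ is unitary on the $L^2$ space of matrix functions. By the mean ergodic theorem, $V_t/t$ converges in $L^2$ to the {\it same} limit $V$ as $t\to+\infty$ and as $t\to-\infty$. The function $V$ is bounded and commutes with $U$. We have $2\pi\int\|V\|=v(\alpha)>0$, and $\int\tr V=0$ because the winding number vanishes. So there is $a>0$ for which the spectral projection $\Pi$ of $V$ for $[2a,\infty)$ is nonzero. It commutes with $U$ and $S$. Put $\tau=\|\Pi1_{\{0\}}\|_2^2=\int\tr\Pi(x)\,dx>0$.

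The functions $V_t/t$ are uniformly bounded. Hence $U^{-t}(X/t)U^t\to V$ strongly on the domain of $X$, which is a core for $V$. It follows that $U^{-t}g(X/t)U^t\to g(V)$ strongly for bounded continuous $g$ \cite[Theorems VIII.25 and VIII.20]{RS}. Taking $g=1$ on $(-\infty,a]$ and $g=0$ on $[2a,\infty)$ gives
\[
\delta(t):=\|1_{\{n:\,n/t\le a\}}U^t\Pi1_{\{0\}}\|_2^2\longrightarrow0\qquad(|t|\to\infty).
\]

Let $\eta>0$, to be chosen later. Put $M=\lfloor\eta/\rho\rfloor$ and $\chi=1_{[0,M)}$. Let $\chi_t=1_{(-\infty,M)}$ for $t\ge0$ and $\chi_t=P_+$ for $t<0$, and set $b_t=\|\chi_tU^t\Pi\chi\|_2^2$. Always $b_t\le dM$. By \eqref{cov}, $b_t\le M\delta(t)$ when $|t|\ge M/a$. Therefore, once $\rho$ is small enough in terms of $\eta$,
\begin{equation}\label{bt}
\sum_te^{-\rho|t|}b_t\le dM(2M/a+1)+M\,o(1/\rho)\le CM^2 .
\end{equation}
Here and in the rest of the proof, $C$ is independent of $\eta$, $\varepsilon$ and $\rho$.

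Consider the trial operator
\[
\Psi(z)=\sum_{t\in\Z}e^{-\rho|t|}z^tU^t\Pi\chi .
\]
We apply Parseval's identity in $z$ three times. First,
\begin{equation}\label{p1}
\int\|\Psi\|_2^2\,dz=\tau M\coth\rho\ge\tau M/\rho .
\end{equation}
Second, the coefficient of $z^{t+1}$ in $Q^\flat\Psi$ is
\[
U\big(e^{-\rho|t+1|}-e^{-\rho|t|}e^{-\rho\sigma}\big)U^t\Pi\chi .
\]
The bracket has norm at most $3\rho e^{-\rho|t|}$. It vanishes on the range of $P_+$ if $t\ge0$, and on the range of $P_-$ if $t<0$. By \eqref{bt}, $\int\|Q^\flat\Psi\|_2^2\,dz\le C\rho^2M^2$. Hence
\begin{equation}\label{p2}
\int\|(1-\Pi_\varepsilon)\Psi\|_2^2\,dz\le C\varepsilon^{-2}M^2\le C\eta\varepsilon^{-2}M/\rho\le\tau M/(2\rho),
\end{equation}
where we now fix $\eta$ so that the last inequality holds. Third, $\Psi^*\Psi=\sum_tp_tz^t\chi U^t\Pi\chi$ with
$p_t=\sum_se^{-\rho(|s|+|t-s|)}\le C\rho^{-1}e^{-\rho|t|/2}$. As $\chi\le\chi_t$, \eqref{bt} gives $\int\|\Psi^*\Psi\|_2^2\,dz\le CM^2/\rho^2$. Combining this with \eqref{p1}, \eqref{p2} and the Cauchy--Schwarz inequality,
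\[
\frac{\tau M}{2\rho}\le\int\tr(\Pi_\varepsilon\Psi\Psi^*)\,dz\le\frac{CM}{\rho}\Big(\int N_\varepsilon\,dz\Big)^{1/2}.\qedhere
\]
\end{proof}

For the upper bound we use two facts about the singular values $s_j$ of a trace class operator. The sum $\sum_js_j^{1/2}$ is subadditive \cite{Mc}, so in any orthonormal basis
\begin{equation}\label{schatten}
\sum_js_j(F)^{1/2}\le\sum_{i,j}|F_{ij}|^{1/2}.
\end{equation}
Also, $|\det(1-K)|$ is the product of the eigenvalues of $|1-K|$. By the min-max principle, the $j$-th largest of those exceeding $1$ is at most $1+s_j(K)$. So if $\|(1-K)y\|\le\delta\|y\|$ on a subspace of dimension $n\ge0$, with $\delta<1$, then
\begin{equation}\label{det}
\ln|\det(1-K)|\le n\ln\delta+\sum_j\ln(1+s_j(K))\le n\ln\delta+\sum_js_j(K)^{1/2}.
\end{equation}

Let $\nu$ be harmonic measure on $\partial\Omega$ at $\alpha_*$. On $J$ it is equivalent to Lebesgue measure.

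\begin{proposition}\label{upper}
Under the hypothesis of Theorem \ref{noball}, there is $C$ such that for all small $\varepsilon,\rho>0$,
\[
\int_J\int N_\varepsilon(\alpha,z,\rho)\,dz\,d\nu(\alpha)\le\frac{C}{\ln(1/\varepsilon)} .
\]
\end{proposition}

\begin{proof}
{\it Step 1: a holomorphic determinant.} Let $T_\pm$ be the truncations of $T$ to the ranges of $P_\pm$, and let $Y=P_+-T_-P_-$. This operator is unitary for real $\alpha$. For an integer $n_0$, \eqref{Q} gives $Y^{-1}Q=1-Z-\Gamma$, where
\begin{align*}
Z&=(T_+\oplus T_-^{-1})D1_{\{|n|\ge n_0\}},\\
\Gamma&=(T_+\oplus T_-^{-1})D1_{\{|n|<n_0\}}+Y^{-1}(T-T_+\oplus T_-)(P_+D+P_-).
\end{align*}
By \eqref{t1}, $\|T_+\oplus T_-^{-1}\|\le e^{C\Im\alpha}$. We fix $n_0$ so large that
\[
\|Z\|\le e^{-\rho-\Im\alpha}\qquad\text{on }\Omega .
\]
By \eqref{t1} and \eqref{t2}, $\|\Gamma(m,n)\|\le Ce^{-2\kappa(|m|+|n|)}$ for some $\kappa>0$. With $w=e^{-\kappa|X|}$ we thus have $\Gamma=w\Gamma_0w$ and $\|\Gamma_0\|\le C$. For $\rho+\Im\alpha>0$ put
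\[
G=(1-Z)^{-1},\qquad F=wGw,\qquad K=\Gamma_0F,\qquad f(\alpha,z,\rho)=\det(1-K).
\]
Since $Y^{-1}Q=(1-Z)(1-Gw\Gamma_0w)$, the operator $Q$ is injective exactly when $f\ne0$.

For $\rho>0$, $G$ is bounded and strongly continuous on $\Omega$, and $w$ is trace class. So $f$ is continuous in $\alpha\in\Omega$ and holomorphic inside. The functions $f(\alpha_*,\cdot,\rho)$ are holomorphic in a fixed annulus around $|z|=1$. As $\rho\to0$ they converge uniformly there to $f(\alpha_*,\cdot,0)\not\equiv0$. Factoring out their zeros near the circle, whose number stays bounded, we see that $\int\ln|f(\alpha_*,z,\rho)|\,dz\ge-C$ for small $\rho$. By subharmonicity in $\alpha$,
\begin{equation}\label{jensen}
\int_{\partial\Omega}\int\ln|f|\,dz\,d\nu\ge-C .
\end{equation}

{\it Step 2: a bound uniform in $\rho$.} We have
\[
G+G^*-1=G^*(1-Z^*Z)G=G(1-ZZ^*)G^* .
\]
For $0<\rho\le1$ this implies $\Re G\ge\frac12$ and
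\begin{equation}\label{GG}
G^*G\le3\rho^{-1}\Re G,\qquad GG^*\le3\rho^{-1}\Re G .
\end{equation}
Also $\|G\|\le2/\rho$. For a unit vector $\varphi$, the function $g=\langle\varphi,G\varphi\rangle$ has positive real part. Kolmogorov's argument gives
\[
\int|g|^{1/2}d\nu\le\sqrt2\int\Re (g^{1/2})\,d\nu=\sqrt2\,\Re (g(\alpha_*)^{1/2})\le C .
\]
By polarization the same bound holds for every matrix element of $G$. So $\mathcal N=\sum_{i,j}|F_{ij}|^{1/2}$, taken in the standard basis, satisfies
\begin{equation}\label{kolm}
\int_{\partial\Omega}\mathcal N\,d\nu\le C\qquad\text{uniformly in }z,\rho .
\end{equation}
By \eqref{schatten} and \eqref{det}, $\ln|f|\le C\mathcal N$ on all of $\partial\Omega$.

{\it Step 3: approximate null vectors make $f$ small.} Let $\alpha\in J$, and let $k$ be the number of eigenvalues of $\Re F$ exceeding $\varepsilon^{-1/2}$. By \eqref{schatten}, $k\le2\varepsilon^{1/4}\mathcal N$. By \eqref{GG}, each of $Gw$ and $wG$ has norm at most $\beta=(3\varepsilon^{-1/2}/\rho)^{1/2}$ on a subspace of codimension at most $k$.

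Take an integer $N\le N_\varepsilon$. As $P_++P_-D$ is an invertible contraction, \eqref{Qreal} provides a subspace of dimension $N$ on which $\|Qu\|\le\varepsilon\rho\|u\|$. For $u$ in it, set $r=Y^{-1}Qu$ and $y=\Gamma_0wu$. Then
\[
u=Gr+Gwy,\qquad (1-K)y=\Gamma_0wGr .
\]
After imposing at most $2k$ linear conditions on $u$, we have $\|Gwy\|\le\beta\|y\|$ and $\|wGr\|\le\beta\|r\|$. The first identity gives $\|u\|\le2\varepsilon\|u\|+\beta\|y\|$. So $\|u\|\le2\beta\|y\|$, and $u\mapsto y$ is injective. The second gives
\[
\|(1-K)y\|\le C\beta^2\varepsilon\rho\|y\|\le\varepsilon^{1/3}\|y\|
\]
for small $\varepsilon$. Now \eqref{det} yields
\[
\ln|f|\le-\tfrac13\big(N_\varepsilon-4\varepsilon^{1/4}\mathcal N\big)\ln(1/\varepsilon)+C\mathcal N\qquad\text{on }J .
\]
We insert this into \eqref{jensen}, use $\ln|f|\le C\mathcal N$ on the other three sides of $\Omega$, and apply \eqref{kolm}.
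\end{proof}

\noindent{\bf Proof of Theorem \ref{noball}.}
Put $h(\alpha)=\inf_{k\ge1}\liminf_{j\to\infty}\int N_{1/k}(\alpha,z,1/j)\,dz$. By Fatou's lemma and Proposition \ref{upper}, $\int_Jh\,d\nu=0$. By Proposition \ref{lower}, $h>0$ at every ballistic irrational frequency. Such frequencies therefore form a null set. \qed

\section{Pure point spectrum}

We next show that non-ballistic frequencies are, almost surely, localized.

\begin{theorem}\label{pp}
For almost every $\alpha\in J$ with $v(\alpha)=0$, the operator $U$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{theorem}

For irrational $\alpha$ and small real $s$, let
\[
\mathcal L(s)=\inf_{t\ge1}\frac1t\int\ln\|A_t(x+is)\|\,dx
\]
be the top Lyapunov exponent. It is a convex function of $s$. We use two published results. The quantization of acceleration, due to Avila and extended to all dimensions by Avila, Jitomirskaya and Sadel \cite{AJS}, implies that the right derivative of $\mathcal L$ belongs to $(2\pi/d!)\Z$ at every $s$. Furman's theorem \cite{Fu} states that $\limsup_{t\to\infty} t^{-1}\sup_x\ln\|A_t(x+is)\|\le\mathcal L(s)$.

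\begin{lemma}\label{sub}
If $\alpha$ is irrational and $v(\alpha)=0$, there is $\eta>0$ such that
\[
\sup_{|\Im x|\le\eta}\|A_t(x)^{\pm1}\|=e^{o(t)}\qquad(t\to\infty).
\]
\end{lemma}

\begin{proof}
Since $A_t$ is unitary on the real line, $\mathcal L(0)=0$, and for each $t$ Taylor's formula gives
\[
\mathcal L(s)\le\frac{|s|}t\int\|\partial_xA_t\|\,dx+O_t(s^2).
\]
So $\mathcal L(s)\le o(|s|)$, and by convexity both one-sided derivatives at $0$ vanish. By quantization, $\mathcal L=0$ on some interval $[-\eta,\eta]$. Furman's theorem on the lines $\Im x=\pm\eta$ and the maximum principle bound $A_t$. For the inverse, use $A_t(x)^{-1}=A_t(\bar x)^*$.
\end{proof}

Let $\Lambda=[-L,L]$, and let $\Sigma_L$ be the spectrum of the unitary matrix $U_\Lambda$, whose size is $N=d(2L+1)$.

\begin{lemma}\label{box}
Suppose that $v(\alpha)=0$ and $\inf_{t\ge1}t^2\|t\alpha\|_{\R/\Z}>0$. There is $\gamma>0$ such that the following holds for all large $L$. If $|\lambda|=1$, $\dist(\lambda,\Sigma_L)\ge L^{-4}$, and $\psi$ is a polynomially bounded solution of $U\psi=\lambda\psi$, then
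\[
\|\psi_0\|\le e^{-\gamma L/2}\sum_ke^{-c|k|_\Lambda}\|\psi_k\| .
\]
\end{lemma}

\begin{proof}
Let $\Delta=U-U_\Lambda\oplus U_{\Lambda^c}$. It obeys \eqref{t2}. Since $(1-\bar\lambda U_\Lambda)1_\Lambda\psi=\bar\lambda1_\Lambda\Delta\psi$, we have
\[
\psi_0=\sum_kR_k(\bar\lambda)\psi_k,\qquad R_k(z)=z\big[(1-zU_\Lambda)^{-1}1_\Lambda\Delta\big](0,k).
\]
Let $P(z)=\det(1-zU_\Lambda)$. By Cramer's rule, $PR_k$ is a matrix polynomial of degree at most $N$. We estimate $P$ and $PR_k$ separately.

{\it The singular factor.} By \eqref{cov}, $U^t(n,n)=e(tn\alpha)U^t(0,0)$. Summing the geometric series and using \eqref{t3},
\[
|\tr U_\Lambda^t|\le\frac d{\|t\alpha\|_{\R/\Z}}+d\sum_{n\in\Lambda}\min\{2,C^te^{-c|n|_\Lambda}\}\le Ct^2\qquad(t\ge1).
\]
Lemma \ref{detlemma} in Appendix B then gives, for each fixed $0<\rho\le1$,
\begin{equation}\label{P}
|P(z)|\le C_\rho\ \text{ for }|z|=e^{-\rho},\qquad |P(\bar\lambda)|\ge e^{-CL^{2/3}\ln L}.
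\end{equation}

{\it The regular factor.} Let $\gamma=\min\{2\pi\eta,c,1\}$, with $\eta$ from Lemma \ref{sub} and $c$ from \eqref{t2}. Set $\rho=\gamma/(8d)$ and let $|z|=e^{-\rho}$. By \eqref{U} and Lemma \ref{sub}, $\|U^t(m,n)\|\le e^{o(t)-\gamma|m-n|}$. So $G=\sum_{t\ge0}z^tU^t$ satisfies $\|G(m,n)\|\le Ce^{-\gamma|m-n|}$. Since $|m|+|m|_\Lambda\ge L$ for every $m$, \eqref{t2} gives
\[
\|(G\Delta)(0,k)\|\le Ce^{-\gamma L-c|k|_\Lambda},\quad \|1_{\{0\}}G\Delta\|\le Ce^{-\gamma L},\quad \|\Delta1_{\{k\}}\|\le Ce^{-c|k|_\Lambda}.
\]
The operator $\hat G=(1-z(U_\Lambda\oplus U_{\Lambda^c}))^{-1}$ has norm at most $2/\rho$, and the resolvent identity gives $\hat G\Delta=G\Delta-zG\Delta\hat G\Delta$. As $R_k(z)=z(\hat G\Delta)(0,k)$, we get
\[
\|P(z)R_k(z)\|\le Ce^{-\gamma L-c|k|_\Lambda}\qquad\text{for }|z|=e^{-\rho}.
\]
Apply the maximum principle to $z^{-N}PR_k$ outside this circle. On $|z|=1$ the same bound holds with an additional factor $e^{\rho N}\le Ce^{\gamma L/4}$. Dividing by $P(\bar\lambda)$ and using \eqref{P}, we obtain $\|R_k(\bar\lambda)\|\le e^{-\gamma L/2-c|k|_\Lambda}$ for large $L$.
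\end{proof}

\begin{lemma}\label{double}
For almost every $\alpha\in J$ and all large $|n|$, with $L=\lfloor|n|/3\rfloor$,
\[
\dist\big(\Sigma_L,e(n\alpha)\Sigma_L\big)\ge2L^{-4}.
\]
\end{lemma}

\begin{proof}
By Rellich's theorem for analytic families of normal matrices \cite[Ch.~II]{Kato}, the eigenvalues of $U_\Lambda$ can be written as $e(\vartheta_j(\alpha))$, $1\le j\le N$, with $\vartheta_j$ real analytic on $J$. By \eqref{t1},
\[
|\vartheta_j'|\le\|\partial_\alpha U_\Lambda\|/(2\pi)\le L+C .
\]
For large $|n|$, each function $g=\vartheta_i-\vartheta_j-n\alpha$ therefore satisfies $L/2\le|g'|\le6L$. The set where $\|g\|_{\R/\Z}\le L^{-4}$ consists of at most $CL$ intervals of length at most $4L^{-5}$. Summing over $i,j$, the claimed inequality fails on a set of measure $O(n^{-2})$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{pp}.}
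Almost every $\alpha$ satisfies the Diophantine condition of Lemma \ref{box} and the conclusion of Lemma \ref{double}. Fix such an $\alpha$ with $v(\alpha)=0$. Let $\psi\ne0$ solve $U\psi=\lambda\psi$, with $|\lambda|=1$ and $\|\psi_n\|\le C(1+n^2)$. By \eqref{cov}, $S^{-n}\psi$ solves the same equation with $e(-n\alpha)\lambda$ in place of $\lambda$. In particular we may assume $\psi_0\ne0$.

For large $L$ we must have $\dist(\lambda,\Sigma_L)<L^{-4}$, since otherwise Lemma \ref{box} gives $\|\psi_0\|\le CL^2e^{-\gamma L/2}$. Take $|n|$ large and $L=\lfloor|n|/3\rfloor$. By Lemma \ref{double}, $\dist(e(-n\alpha)\lambda,\Sigma_L)\ge L^{-4}$. Lemma \ref{box}, applied to $S^{-n}\psi$, gives $\|\psi_n\|\le Cn^2e^{-\gamma|n|/6}$. Thus $\psi$ decays exponentially.

We conclude by Shnol's argument. Let $\varphi_j$ be the standard basis vectors, and let $\mu$ be the spectral measure of one of them, $\varphi$. Each measure $\mathcal B\mapsto\langle\varphi_j,1_{\mathcal B}(U)\varphi\rangle$ has a density with respect to $\mu$, of $L^1(\mu)$ norm at most $1$. For $\mu$-almost every $\lambda$, these densities are the coordinates of a solution of $U\psi=\lambda\psi$ with $\sum\|\psi_n\|/(1+n^2)<\infty$. Its coordinate along $\varphi$ equals $1$. By the above, $\mu$ is carried by the countable set of eigenvalues of $U$. \qed

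\section{Complexified frequencies}

We now verify the hypothesis of Theorem \ref{noball} near any real frequency at which the cocycle grows slowly in a strip. For $\Im\alpha>0$ the cocycle defines a vector bundle on the elliptic curve $\C/(\Z+\alpha\Z)$, and the next lemma is in essence a semistability statement (compare \cite{At}). The proof needs only convexity.

\begin{lemma}\label{inj}
Let $\alpha_0\in I$, $\eta>0$ and $t\ge1$. Suppose that $A$ and $A^{-1}$ extend holomorphically to a neighborhood of $\{\alpha_0\}\times\{|\Im x|\le2\eta\}$, and that at $\alpha=\alpha_0$
\begin{equation}\label{slow}
\|A_t(x)^{\pm1}\|<e^{t\eta/d}\qquad\text{for }|\Im x|\le\eta .
\end{equation}
Then for every small $\epsilon>0$, the operator $Q(\alpha_0+i\epsilon,z,0)$ is injective for all but at most $d$ points $z$ of the unit circle.
\end{lemma}

\begin{proof}
Let $\alpha=\alpha_0+i\epsilon$, with $\epsilon$ so small that $t\epsilon<\eta/2$ and \eqref{slow} holds at $\alpha$. Suppose $Qu=0$ with $u\ne0$. Put $\psi=(P_++P_-D)u\neq0$ and $\phi=(P_+D+P_-)u$. Both are in $\ell^2$, $\phi_n=ze(n\alpha)\psi_n$, and $\psi=T\phi$. So $\psi(x)$ is holomorphic for $0<\Im x<\epsilon$, and its $L^2$ boundary values satisfy
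\begin{equation}\label{sec}
z\psi(x+\alpha)=A(x)\psi(x).
\end{equation}
Use \eqref{sec} to define $\psi$ for $-\epsilon<\Im x<0$. The $L^2$ boundary values on the real line agree, so the extension is holomorphic. Iterating in both directions, we obtain a holomorphic solution of \eqref{sec} in $|\Im x|<2\eta$.

Let $\psi^1,\dots,\psi^k$ be such solutions, for points $z_1,\dots,z_k$ of the unit circle. Suppose $\Theta=\psi^1\wedge\dots\wedge\psi^k\not\equiv0$. We claim that $\Theta$ has no zeros. The function $m(s)=\int\ln\|\Theta(x+is)\|\,dx$ is convex. Since $k\le d$, \eqref{slow} and \eqref{sec} give
\[
|m(s+t\epsilon)-m(s)|\le t\eta\qquad(|s|\le\eta).
\]
Taking $s=\pm\eta$, we see that the slope of $m$ increases by at most $2\eta/\epsilon$ on $(-\eta/2,\eta]$. If $\Theta(x_0)=0$, then $\Theta$ vanishes at all points $x_0+j\alpha$ of the strip. At least $\eta/\epsilon$ of them have imaginary part in $(-\eta/2,\eta]$. By Jensen's formula each contributes a jump of at least $2\pi$ to the slope. This contradiction proves the claim.

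Choose such a family with $k$ maximal. By the claim, the vectors $\psi^j(x)$ are independent at every point. By maximality, any nonzero solution $\psi$ of \eqref{sec} with $|z|=1$ equals $\sum c_j\psi^j$, with $c_j$ holomorphic and $1$-periodic. Then $zc_j(x+\alpha)=z_jc_j(x)$. A nonzero Fourier coefficient of some $c_j$ gives $ze(n\alpha)=z_j$. Since $\Im\alpha>0$, this forces $n=0$ and $z=z_j$.
\end{proof}

\section{Reducibility. Proof of Theorems \ref{main}, \ref{law} and \ref{toeplitz}}

The three theorems are consequences of one statement.

\begin{proposition}\label{red}
If $\det A$ has winding number zero and the hypothesis of Theorem \ref{noball} holds, then the cocycle is reducible for almost every $\alpha\in J$.
\end{proposition}

\begin{proof}
By Theorems \ref{noball} and \ref{pp}, for almost every $\alpha\in J$ the analytic solutions of \eqref{coh} span a dense subspace of $L^2(\T,\C^d)$. Fix an irrational $\alpha$ with this property.

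Suppose we have $0\le k<d$ analytic solutions $\psi^j$, with eigenvalues $\lambda_j$, which are orthonormal at every $x$. By density there is an analytic solution $\psi$, with some eigenvalue $\lambda$, such that
\[
\phi(x)=\psi(x)-\sum_{j\le k}\big(\psi^j(x)^*\psi(x)\big)\psi^j(x)
\]
is not identically zero. As $A$ is unitary, $\phi$ also solves \eqref{coh} with eigenvalue $\lambda$. Hence $\|\phi(x)\|$ is invariant under the rotation, and so is a positive constant. We set $\psi^{k+1}=\phi/\|\phi\|$.

After $d$ steps, $B=(\psi^1,\dots,\psi^d)$ is analytic and unitary, and
\[
B(x+\alpha)^{-1}A(x)B(x)=\operatorname{diag}(\bar\lambda_1,\dots,\bar\lambda_d).\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{law}.}
The two cases exclude each other. Suppose (2) fails, so that $v(\alpha_0)=0$ for some irrational $\alpha_0\in I$. By \eqref{wind} and continuity, the winding number is zero throughout $I$. Let $J\subset I$ be any compact interval with $\alpha_0$ in its interior. By Lemma \ref{sub}, the hypotheses of Lemma \ref{inj} hold for a small $\eta$ and a large $t$. So Proposition \ref{red} applies with $\alpha_*=\alpha_0+i\epsilon$. Such intervals $J$ exhaust $I$, and (1) follows. \qed

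\medskip
\noindent{\bf Proof of Theorem \ref{toeplitz}.}
The index of $P_+AP_+$ is minus the winding number of $\det A$, which therefore vanishes. As $s\to+\infty$, we have in norm
\[
Q(is,z,0)\longrightarrow P_+-TP_--zT1_{\{0\}}=T\big(AP_+-P_--z1_{\{0\}}\big).
\]
The operator $AP_+-P_-$ is block triangular with invertible diagonal blocks, and $1_{\{0\}}$ has rank $d$. So the limit is invertible for all but at most $d$ values of $z$. Thus $Q(is,z_*,0)$ is invertible for some $|z_*|=1$ and some $s>0$. Lemma \ref{trunc} allows us to take $J=[-1,1]$ and $b>s$, and Proposition \ref{red} applies. Reducibility here depends only on $\alpha$ modulo $1$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
After rescaling time and $H$, we may assume $\omega=(1,\alpha)$. Set
\[
A(\alpha,x)=\Phi(1,(0,x)).
\]
This map is real analytic on $\R\times\T$. It is homotopic to the identity, so the winding number is zero.

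We check \eqref{slow} at large frequencies. Write $H(s,x)=\bar H(s)+\partial_xY(s,x)$, where $\bar H$ is the average in $x$ and $Y$ is analytic on $\T^2$. Fix $\eta>0$ such that $H$ and $Y$ are holomorphic in $x$ near $|\Im x|\le2\eta$. For $|\Im x|\le\eta$ and large real $\alpha$, the function
\[
\tilde\Phi(s)=\big(1+i\alpha^{-1}Y(s,x+s\alpha)\big)\Phi(s,(0,x))
\]
satisfies $i\tilde\Phi'=(\bar H(s)+O(1/\alpha))\tilde\Phi$ on $[0,1]$. As $\bar H$ is Hermitian, Gronwall's inequality gives $\|A(\alpha,x)^{\pm1}\|\le1+O(1/\alpha)$ in the strip. So \eqref{slow} holds with $t=1$ at a large $\alpha_0$. By Lemma \ref{inj} and Proposition \ref{red}, applied to arbitrarily long intervals around $\alpha_0$, the cocycle is reducible for almost every $\alpha\in\R$.

For such $\alpha$, write $B(x+\alpha)^{-1}A(x)B(x)=e^{-iE}$ with $E$ Hermitian, and define
\[
W(s,x)=\Phi(s,(0,x-s\alpha))\,B(x-s\alpha)\,e^{isE}.
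\]
This map is real analytic, unitary and $1$-periodic in $x$. The conjugacy equation makes it $1$-periodic in $s$. The composition law of the propagator gives $\Phi(t,\theta)W(\theta)=W(\theta+t\omega)e^{-itE}$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{walk}.}
Apply Theorem \ref{law}. If the cocycle is reducible, the functions $A_t^{\pm1}$ are bounded in a strip uniformly in $t$, and the first estimate follows from \eqref{U}. If it is ballistic, \eqref{Vt} gives
$\|XU^t1_{\{0\}}\|_2=\|V_t1_{\{0\}}\|_2\ge t\,v(\alpha)/(2\pi)$, which implies the second. \qed

\appendix
\section{}

\noindent{\bf Proof of Lemma \ref{trunc}.}
The determinant induces an isomorphism $\pi_1(U(d))\to\Z$, so $A^{-1}:J\times\T\to U(d)$ is homotopic to the constant $1$. Subdivide the homotopy finely. Replace each intermediate map by $M(M^*M)^{-1/2}$, where $M$ is a close approximation by a polynomial in $\alpha$ and $e(\pm x)$. The quotients of consecutive maps are then analytic, unitary and close to $1$. Taking logarithms,
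\[
A(\alpha,x)^{-1}=e^{ih_1(\alpha,x)}\cdots e^{ih_p(\alpha,x)},
\]
with $h_j$ Hermitian and real analytic near $J\times\T$. For some $b,c>0$, the multiplication operators $h_j$ are holomorphic in $\alpha$ near $\Omega$ and satisfy $\|h_j(m,n)\|\le Ce^{-4c|m-n|}$ there. If $A$ is independent of $\alpha$, the $h_j$ can be chosen so too, and $b$ is arbitrary. On $\ell^2(\Lambda,\C^d)$ define
\[
T_\Lambda=e^{i1_\Lambda h_11_\Lambda}\cdots e^{i1_\Lambda h_p1_\Lambda}.
\]

Expand the exponentials. The $(m,n)$ block of $T_\Lambda^{\pm1}$ becomes a sum over chains $m=k_0,k_1,\dots,k_s=n$ in $\Lambda$. Let $\ell=\sum|k_{j+1}-k_j|$ be the length of a chain. Since $\sum_n\|h_j(m,n)\|e^{3c|m-n|}\le C_1$, the norms of all terms, weighted by $e^{3c\ell}$, add up to at most $e^{C_1p}$. For $U_\Lambda^t$ with real $\alpha$, the corresponding bound is $e^{C_1pt}$.

As $\ell\ge|m-n|$, we get the first part of \eqref{t1}. Cauchy's estimate gives the second. The differences in \eqref{t2} and \eqref{t3} consist exactly of the chains that visit both $\Lambda$ and $\Lambda^c$. For these, $\ell\ge\max\{|m-n|,|m|_\Lambda,|n|_\Lambda\}$, which gives both bounds. \qed

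\section{}

\begin{lemma}\label{detlemma}
Let $\mathcal U$ be a unitary matrix of size $N\le C_0L$, where $L\ge8$, with $|\tr\mathcal U^t|\le C_0t^2$ for all $t\ge1$. Let $P(z)=\det(1-z\mathcal U)$. Then, with $C$ depending only on $C_0$:
\begin{enumerate}
\item $|\ln|P(z)||\le Cs^{-2}$ for $|z|=e^{-s}$, $0<s\le1$;
\item $\ln|P(z)|\ge-CL^{2/3}\ln L$ if $|z|=1$ and $\bar z$ is at distance at least $L^{-4}$ from the spectrum of $\mathcal U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\ln|P(z)|=-\Re\sum_{t\ge1}z^t\tr\mathcal U^t/t$.

For (2), put $s=L^{-1/3}$ and $r=e^{-s}$. For an eigenvalue $\mu$, let $y=|1-z\mu|\ge L^{-4}$. Then $|1-rz\mu|^2=(1-r)^2+ry^2\le s^2+y^2$. Since $s^2/y^2\le L^8$ and $1-r^2\ge s$,
\[
\ln\frac{|1-rz\mu|}{|1-z\mu|}\le\frac12\ln\Big(1+\frac{s^2}{y^2}\Big)\le C\ln L\,\frac{s^2}{s^2+y^2}\le Cs\ln L\,\frac{1-r^2}{|1-rz\mu|^2}.
\]
The Poisson kernels on the right add up to
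\[
N+2\Re\sum_{t\ge1}(rz)^t\tr\mathcal U^t\le N+Cs^{-3}\le CL .
\]
Hence $\ln|P(z)|\ge\ln|P(rz)|-CsL\ln L$, and (1) completes the proof.
\end{proof}

\footnotesize
\begin{thebibliography}{99}
\bibitem{At} M. F. Atiyah, Vector bundles over an elliptic curve, Proc. London Math. Soc. 7 (1957).
\bibitem{AJS} A. Avila, S. Jitomirskaya and C. Sadel, Complex one-frequency cocycles, J. Eur. Math. Soc. 16 (2014).
\bibitem{BM} R. Badii and P. F. Meier, Comment on ``Chaotic Rabi oscillations under quasiperiodic perturbation'', Phys. Rev. Lett. 58 (1987).
\bibitem{BJL} P. M. Blekher, H. R. Jauslin and J. L. Lebowitz, Floquet spectrum for two-level systems in quasiperiodic time-dependent fields, J. Stat. Phys. 68 (1992).
\bibitem{BG} J. Bourgain and M. Goldstein, On nonperturbative localization with quasi-periodic potential, Ann. of Math. 152 (2000).
\bibitem{BRS} J. Breuer, E. Ryckman and B. Simon, Equality of the spectral and dynamical definitions of reflection, Comm. Math. Phys. 295 (2010).
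\bibitem{CW} C. Cedzich and A. H. Werner, Anderson localization for electric quantum walks and skew-shift CMV matrices, Comm. Math. Phys. 387 (2021).
\bibitem{CMC} P. J. D. Crowley, I. Martin and A. Chandran, Topological classification of quasiperiodically driven quantum systems, Phys. Rev. B 99 (2019).
\bibitem{El} L. H. Eliasson, Ergodic skew-systems on $\T^d\times SO(3,\R)$, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{Fr} K. Fr\k{a}czek, On the degree of cocycles with values in the group $SU(2)$, Israel J. Math. 139 (2004).
\bibitem{Fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem{GFP} D. R. Grempel, S. Fishman and R. E. Prange, Localization in an incommensurate potential: an exactly solvable model, Phys. Rev. Lett. 49 (1982).
\bibitem{HY} H. He and J. You, Full measure reducibility for generic one-parameter family of quasi-periodic linear systems, J. Dynam. Differential Equations 20 (2008).
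\bibitem{HPZ} X. Hou, Y. Pan and Q. Zhou, Dynamical classification of analytic one-frequency quasi-periodic $SO(3,\R)$-cocycles, Adv. Math. (2024).
\bibitem{J99} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999).
\bibitem{JL} S. Jitomirskaya and W. Liu, Arithmetic spectral transitions for the Maryland model, Comm. Pure Appl. Math. 70 (2017).
\bibitem{Ka} N. Karaliolios, Global aspects of the reducibility of quasiperiodic cocycles in semisimple compact Lie groups, M\'em. Soc. Math. Fr. 146 (2016).
\bibitem{Kato} T. Kato, Perturbation Theory for Linear Operators, Springer, 1976.
\bibitem{K99} R. Krikorian, R\'eductibilit\'e presque partout des flots fibr\'es quasi-p\'eriodiques \`a valeurs dans des groupes compacts, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem{K01} R. Krikorian, Global density of reducible quasi-periodic cocycles on $\T^1\times SU(2)$, Ann. of Math. 154 (2001).
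\bibitem{MRH} I. Martin, G. Refael and B. Halperin, Topological frequency conversion in strongly driven quantum systems, Phys. Rev. X 7 (2017).
\bibitem{Mc} C. A. McCarthy, $c_p$, Israel J. Math. 5 (1967).
\bibitem{PDG} Y. Pomeau, B. Dorizzi and B. Grammaticos, Chaotic Rabi oscillations under quasiperiodic perturbation, Phys. Rev. Lett. 56 (1986).
\bibitem{PS} A. Pressley and G. Segal, Loop Groups, Oxford University Press, 1986.
\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics I, Academic Press, 1972.
\bibitem{SW} Y. Shi and L. Wen, All coupling Anderson localization in the quantum kicked rotor model, arXiv:2611.18320.
\bibitem{Si} B. Simon, Almost periodic Schr\"odinger operators IV. The Maryland model, Ann. Physics 159 (1985).
\end{thebibliography}

\end{document}
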